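\documentclass[12pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\stepcounter{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\GL}{GL}

\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bH{\mathbb{H}}
\def\bG{\mathbb{G}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\bM{\mathbf{M}}
\def\bV{\mathbf{V}}
\def\et{\textup{\'et}}
\def\an{\mathrm{an}}
\def\ol{\overline}
\def\wt{\widetilde}

\title[Cohomology jump loci of rigid analytic varieties]{Fundamental groups and cohomology jump loci of smooth proper rigid analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

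\begin{document}

\begin{abstract}
The cohomology jump loci of rank one local systems on a smooth projective variety, or on a compact K\"ahler manifold, are linear. We show that this structure theorem fails completely for smooth proper rigid analytic varieties: every subvariety of a torus defined over $\bQ$ occurs in an $\ell$-adic jump locus. For this we prove that, for every finitely presented group $G$, the group $G\times\bZ$ is the topological fundamental group of a smooth proper rigid analytic variety. Up to the factor $\bZ$, this is a non-archimedean analog of a theorem of Taubes.
\end{abstract}

\maketitle

\section*{}

This note is about the rank one local systems with non-vanishing cohomology on a smooth proper rigid analytic variety. In complex geometry, such local systems form linear sets if the manifold is K\"ahler, and essentially arbitrary sets otherwise. Rigid analytic varieties have features in common with both classes of manifolds. We decide which of the two behaviors they follow.

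Let $K$ be an algebraically closed field, complete with respect to a nontrivial non-archimedean absolute value, and let $\ell$ be a prime invertible in the residue field. Let $X$ be a smooth proper connected rigid analytic variety over $K$. We view $X$ as a Berkovich space and write $|X|$ for the underlying topological space. This space is compact and locally contractible, see \cite{B3}.

Let $\Pi\cong\bZ_\ell^b$ be the largest torsion-free abelian pro-$\ell$ quotient of the \'etale fundamental group of $X$. Its continuous characters form a polydisc,
$$
\bM(X)=\Hom(\Pi,\ol{\bQ}_\ell^{\,*})\cong D^b,\qquad D=\{t\in\ol{\bQ}_\ell\mid |t-1|<1\}.
$$
A character $\chi$ gives a rank one local system $L_\chi$, and the cohomology jump loci are
$$
\bV^i(X)=\{\chi\in\bM(X)\mid H^i_\et(X,L_\chi)\neq 0\}.
$$
Call a subset of $\bM(X)$ \emph{linear} if it is the translate, by a character of finite order, of the group of characters of a torsion-free quotient of $\Pi$. If $X$ is projective, then $\bV^i(X)$ is a finite union of linear subsets. The problem is whether this remains true for all $X$. The answer is negative, already for $i=1$.

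\begin{theorem}\label{thmMain}
(i) For every finitely presented group $G$ there is a smooth proper connected rigid analytic variety $X$ over $K$, of dimension $10$, such that
$$
\pi_1(|X|)\cong G\times\bZ.
$$

(ii) Let $k\ge 2$ and let $Z\subset\bG_m^k$ be any Zariski closed subset defined over $\bQ$. Then there is such a variety $X$ with $\bM(X)\cong D^k\times D$ and
$$
\bV^1(X)=\{1\}\cup\big((Z\cap D^k)\times\{1\}\big).
$$
\end{theorem}

For example, the line $t_1+t_2=2$ gives a jump locus which is a curve through the trivial character and contains no other torsion point. The point $(1+\ell,1)$ gives a jump locus with an isolated point of infinite order. We do not know if the factor $\bZ$ in (i) can be removed, and we make no claim for $\ell$ equal to the residue characteristic.

For complex projective manifolds, the structure theorem goes back to Green--Lazarsfeld \cite{GL} and Simpson \cite{S1}. It was extended to compact K\"ahler manifolds by Wang \cite{W2}, and to $\ell$-adic local systems in positive characteristic by Esnault--Kerz \cite{EK}. A reason to hope for a rigid analytic version is the theorem of Scholze \cite{Sc} that the Hodge--de Rham spectral sequence degenerates for every smooth proper rigid analytic variety over a $p$-adic field, with no hypothesis of K\"ahler type.

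On the other side, Taubes \cite{Ta} proved that every finitely presented group is the fundamental group of a compact complex threefold. The same holds for singular complex projective varieties, by work of Simpson \cite{S2}, Kapovich--Koll\'ar \cite{KK} and Kapovich \cite{K}. That finitely presented groups have arbitrary jump loci is known, see \cite{SYZ,W1}; we recall the short argument below.

The main idea of the proof is to divide an open subset of an infinite toric variety by a discrete group of monomial transformations. Over $\bC$, this is how one obtains the Inoue--Hirzebruch surfaces \cite{I} and their higher-dimensional relatives due to Tsuchihashi \cite{Ts} and Sankaran \cite{Sa}. Here the group is the product of an arithmetic lattice of hyperbolic $3$-space with an infinite cyclic group of units. The group $G$ enters through a theorem of Panov--Petrunin \cite{PP} on hyperbolic orbifolds, which was used for a similar purpose in \cite{K}.

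\section{Proof of Theorem \ref{thmMain}}

Both parts will follow from the next statement, which compares the topology of $|X|$ with the \'etale cohomology of $X$.

\begin{theorem}\label{thmPrecise}
For every finitely presented group $G$ there is a smooth proper connected rigid analytic variety $X$ over $K$, of dimension $10$, such that:

(a) $\pi_1(|X|)\cong G\times\bZ$;

(b) if $E$ is a finite extension of $\bQ_\ell$ and $\rho$ is a representation of $G\times\bZ$ on a finite free $\cO_E$-module, with associated local system $L_\rho$, then the natural map
$$
H^1(G\times\bZ,\rho)\longrightarrow H^1_\et(X,L_\rho)
$$
is an isomorphism.
\end{theorem}

Let us first deduce Theorem \ref{thmMain} (ii). Let $Z$ be defined by $f_1,\dots,f_s\in\bZ[t_1^{\pm1},\dots,t_k^{\pm1}]$. In the free group on $x_1,\dots,x_k$, put $x^u=x_1^{u_1}\cdots x_k^{u_k}$ for $u\in\bZ^k$. For a word $y$ and a Laurent polynomial $f=\sum c_ut^u$, let $y^f$ be the product, in some order, of the words $x^uy^{c_u}(x^u)^{-1}$. Set
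$$
G=\big\langle x_1,\dots,x_k \ \big|\ [x_i,x_j]^{f_a}\ \text{ for all } i,j,a\big\rangle .
$$
The abelianization of $G$ is $\bZ^k$. Let $\chi\neq1$ be a character, and let $z$ be a $1$-cocycle of the free group with coefficients in $\chi$. Then
$$
z\big([x_i,x_j]^{f_a}\big)=f_a(\chi)\,z([x_i,x_j]).
$$
If $\chi\in Z$, every $z$ descends to $G$, so $\dim H^1(G,\chi)=k-1>0$. If $\chi\notin Z$, a cocycle of $G$ vanishes on all $[x_i,x_j]$, so $H^1(G,\chi)=H^1(\bZ^k,\chi)=0$. By the K\"unneth formula, the characters of $G\times\bZ$ with nonzero $H^1$ form the set $\{1\}\cup(Z\times\{1\})$. Now take $X$ as in Theorem \ref{thmPrecise}. Part (b) for the trivial representation identifies $\Pi$ with $\bZ^{k+1}\otimes\bZ_\ell$, and part (b) for characters computes $\bV^1(X)$.

We turn to the construction of $X$. Let $\varphi=(1+\sqrt5)/2$ and $N=\bZ[\varphi]^4$, a lattice of rank $8$, with dual lattice $M=\Hom(N,\bZ)$. Consider the quadratic form
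\begin{align*}
q&=x_1^2+x_2^2+x_3^2+2x_4^2-\varphi x_1x_2-x_2x_3-2x_3x_4\\
&=\big(x_1-\tfrac{\varphi}{2}x_2\big)^2+\tfrac12(x_2-x_3)^2+\tfrac12(x_3-2x_4)^2+\tfrac{1-\varphi}{4}\,x_2^2 .
\end{align*}
The two real embeddings of $\bQ(\sqrt5)$ give a decomposition $N_\bR=V\oplus V'$. The form $q$ has signature $(3,1)$ on $V$, and its conjugate $q'$ is positive definite on $V'$. Let $C\subset V$ be one of the two convex cones on which $q<0$, so that $C/\bR_{>0}$ is the hyperbolic space $\bH^3$. Write $|v|=\sqrt{-q(v)}$ for $v\in C$, and $|v'|=\sqrt{q'(v')}$ for $v'\in V'$.

The reflections in the four basis vectors preserve $N$ and $C$. They generate the cocompact Coxeter group $[5,3,4]$, the symmetry group of the tiling of $\bH^3$ by right-angled dodecahedra. Panov and Petrunin \cite{PP} proved that, for every finitely presented $G$, the reflection group of the right-angled dodecahedron has a subgroup $\Gamma$ of finite index such that the topological space $\bH^3/\Gamma$ has fundamental group $G$. Fix such a $\Gamma$. By \cite{A}, the quotient of $\Gamma$ by the subgroup generated by its elements of finite order is $G$.

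Multiplication by the unit $\varphi^2$ commutes with $\Gamma$. It acts by $\varphi^2$ on $V$ and by $\varphi^{-2}$ on $V'$. Put
$$
\Lambda=\Gamma\times\langle\varphi^2\rangle\subset\GL(N),\qquad U=C\times V',\qquad W=C\times(V'\setminus\{0\}).
$$
If $\Lambda_{f}$ denotes the subgroup of $\Lambda$ generated by the elements of finite order, then
\begin{equation}\label{eqG}
\Lambda/\Lambda_{f}\cong G\times\bZ .
\end{equation}
The group $\Lambda$ acts properly discontinuously and cocompactly on each of the spaces
\begin{equation}\label{eqProper}
C\cong\bH^3\times\bR,\qquad W/\bR_{>0}\cong\bH^3\times S^3\times\bR .
\end{equation}
Indeed, the last coordinates are $\log|v|$ and $\log(|v|/|v'|)$; they are preserved by $\Gamma$ and translated by $\varphi^2$. The function $\nu(v,v')=|v|\,|v'|$ on $U$ is $\Lambda$-invariant.

\begin{lemma}\label{lemFan}
There is a $\Lambda$-invariant fan $\Sigma$ of unimodular cones in $N_\bR$, with support $W\cup\{0\}$, which is locally finite on $W$ and has finitely many $\Lambda$-orbits of cones.
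\end{lemma}

\begin{proof}
Given $w\in W$, choose a basis $l_1,\dots,l_8$ of $M_\bQ$, positive at $w$, such that the cone $\{l_1,\dots,l_8\ge0\}$ lies in $W\cup\{0\}$. For a large integer $R$, the function
$$
\max\big(0,\min(l_i,Rl_1,\dots,Rl_8)\big)
$$
is supported on this cone and equals $l_i$ near $w$. By cocompactness in \eqref{eqProper}, we can choose finitely many such functions $g_a$ so that, on a conical neighborhood of any point of $W$, eight of the translates $g_a\circ\lambda$, $\lambda\in\Lambda$, are positive and linearly independent linear forms. By properness, the supports of these translates form a locally finite family in $W$, of multiplicity at most some $r$.

For $1\le j\le r$, let $f_{a,j}(w)$ be the $j$-th largest of the numbers $g_a(\lambda w)$, $\lambda\in\Lambda$, counted with multiplicity. These functions define a $\Lambda$-invariant map $f\colon W\cup\{0\}\to\bR^e$. We can cover $W$ by the $\Lambda$-translates of finitely many rational polyhedral cones $\tau\subset W\cup\{0\}$ on each of which $f$ is rational linear and injective. For this, take small cones inside the above neighborhoods, and subdivide them until all nonzero $g_a\circ\lambda$ are linear and totally ordered.

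As $\tau,\tau'$ range over the cones of this cover, there are only finitely many images $f(\tau\cap\tau')$. Choose a finite complete rational fan $\Theta$ in $\bR^e$ such that each of them is a union of cones of $\Theta$. The cones
$$
(f|_\tau)^{-1}(\theta),\qquad \theta\in\Theta,\quad \theta\subset f(\tau),
$$
form a fan. Indeed, this collection is closed under taking faces. The intersection of two of its members has image $f(\tau\cap\tau')\cap\theta\cap\theta'$. This is a convex union of faces of $\theta$, hence a face of $\theta$, and similarly a face of $\theta'$. The fan so obtained has all the required properties except unimodularity.

Pass to the barycentric subdivision, using in each cone the sum of its primitive generators. The rays of a new cone come from old cones of distinct dimensions. Hence every $\Lambda$-orbit in $W$ now meets each cone in at most one point, and this persists under refinement. We may therefore run the usual resolution by star subdivisions \cite[Section 2.6]{F}, subdividing at a whole orbit of lattice points at each step. It terminates since there are finitely many orbits of cones.
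\end{proof}

Let $Y$ be the toric scheme over $K$ defined by $\Sigma$. It is smooth, separated and locally of finite type, and $\Lambda$ acts on it. Recall from \cite[Section 3]{Pa} that there is a Hausdorff space $N_\Sigma$ and an equivariant proper surjection
$$
\trop\colon |Y^\an|\longrightarrow N_\Sigma=\bigsqcup_{\sigma\in\Sigma}N_\bR/\bR\sigma .
$$
Since $W$ is open, all maximal cones $\tau$ have dimension $8$. Each of them gives a chart $\mathbb{A}^8\subset Y$, on which $\trop$ is the map $(-\log|z_1|,\dots,-\log|z_8|)$ to the open subset $(-\infty,\infty]^8$ of $N_\Sigma$. The closure of $\tau$ is $\ol\tau=[0,\infty]^8$. By a \emph{box} we mean a product of intervals of the form $(a,b)$ or $(a,\infty]$, with $a,b$ finite, in such a chart. Define
$$
\ol U=U\cup\bigsqcup_{\sigma\neq0}N_\bR/\bR\sigma\ \subset N_\Sigma .
$$

\begin{lemma}\label{lemTrop}
The set $\ol U$ is open in $N_\Sigma$ and contractible. The action of $\Lambda$ on $\ol U$ is properly discontinuous and cocompact.
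\end{lemma}

\begin{proof}
Let $x$ lie in the stratum of a cone $\sigma\ne0$. Take a box around $x$ whose unbounded factors are $(R,\infty]$. Its intersection with $N_\bR$ stays within a bounded distance of $\sigma$, and moves off to infinity as $R\to\infty$. Since $\sigma\setminus\{0\}$ lies in the open cone $W$, for large $R$ this intersection lies in $W$ and has relatively compact image in $W/\bR_{>0}$. Thus $\ol U$ is open, and $\nu$ extends to a continuous function $\ol U\to[0,\infty]$ with value $\infty$ on $\ol U\setminus U$. The charts show that $\ol U$ is a topological manifold with boundary. Its interior $U$ is convex, so $\ol U$ is contractible.

For proper discontinuity, we must show that any two points $x,x'\in\ol U$ have open neighborhoods $B,B'$ such that $\lambda B$ meets $B'$ for only finitely many $\lambda$. Since $U$ is dense, it is enough to test this inside $U$. If $x,x'\in U$, use the projection to $C$ and \eqref{eqProper}. If $x,x'\notin U$, use the boxes above and the projection to $W/\bR_{>0}$. In the remaining case, the invariant function $\nu$ separates $x$ and $x'$.

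The set $\{\nu\le1\}$ is proper over $C$, so it is compact modulo $\Lambda$. Next, let $\sigma\neq0$. The finitely many cones containing $\sigma$ cover a neighborhood of a point in its relative interior, so their images cover $N_\bR/\bR\sigma$. Hence $\{\nu\ge1\}$ is covered by the sets $\ol\tau\cap\{\nu\ge1\}$. These are compact, and there are finitely many of them modulo $\Lambda$.
\end{proof}

Let $\cT=\trop^{-1}(\ol U)$, an open subspace of $Y^\an$. The action of $\Lambda$ on $\cT$ is not free, and we correct this in the standard way. By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma_0$ of finite index. Put $\Lambda_0=\Gamma_0\times\langle\varphi^2\rangle$ and $F=\Lambda/\Lambda_0$.

There is a smooth complete intersection surface over the valuation ring $\cO_K$ on which $F$ acts freely. Over the residue field this is the Godeaux--Serre construction \cite[Proposition 15]{Se}, carried out in the projective space of a large multiple of the regular representation. The defining forms are linear combinations of orbit sums of monomials, so they lift to invariant forms over $\cO_K$. Smoothness and freeness hold for the lift by properness. Let $P$ be its generic fiber, and define
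$$
\wt X=\cT\times P^\an,\qquad X=\wt X/\Lambda,
$$
where $\Lambda$ acts diagonally.

Since $\trop$ is proper, Lemma \ref{lemTrop} shows that $\Lambda$ acts properly discontinuously and cocompactly on $|\wt X|$. The torsion-free group $\Lambda_0$ therefore acts freely on $|\wt X|$, and $\wt X/\Lambda_0$ is a compact Hausdorff analytic space locally isomorphic to $\wt X$. It is smooth and has no boundary, hence it is proper. The finite group $F$ acts on it freely in the sense of analytic spaces, because it does so on $P$. So the quotient $X$ exists by \cite[Theorem 1.2.2]{CT}, and it is smooth and proper of dimension $10$. The same is then true of the associated rigid analytic variety \cite[Section 3.3]{B1}. The map $\wt X\to X$ is an \'etale Galois covering with group $\Lambda$, and $|X|=|\wt X|/\Lambda$.

\begin{rmk}
The space $\cT$ is defined over every non-archimedean field. If $K=\bC_p$, the equations of $P$ can be chosen over a finite extension of $\bQ_p$. Hence $X$ is then defined over a $p$-adic field, as in the setting of \cite{Sc}.
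\end{rmk}

\begin{lemma}\label{lemCover}
We have:

(i) $|\wt X|$ is connected and simply connected;

(ii) $H^1_\et(\wt X,\bZ/n)=0$ for every power $n$ of $\ell$.
\end{lemma}

\begin{proof}
(i) Consider the proper surjections of locally compact Hausdorff spaces
$$
|\wt X|\longrightarrow|\cT|\longrightarrow\ol U .
$$
A fiber of the first map is the Berkovich space of a smooth proper connected variety with good reduction. A fiber of the second is that of an affinoid torus $\{|z_i|=r_i\}$. Both are contractible, see \cite[Theorem 5.2]{B3} and \cite[Chapter 6]{B1}. So, for either map, a torsor under a discrete group has a section over each fiber. By properness this section extends over the preimage of a neighborhood. Since the fibers are connected, the torsor comes from the base. Now (i) follows from the contractibility of $\ol U$.

(ii) We have $H^1_\et(P,\bZ/n)=0$ by the Lefschetz theorem. By the comparison and proper base change theorems \cite[Section 7]{B2}, it suffices to prove that $H^1_\et(\cT,\mu_n)=0$. Let $\mathcal{R}^i$ be the sheaf on $\ol U$ associated with
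$$
B\longmapsto H^i_\et(\trop^{-1}(B),\mu_n).
$$
If $B$ is a box, then $\trop^{-1}(B)$ is a product of open discs and open annuli. It is connected, and its $H^1$ is the free $\bZ/n$-module on the Kummer classes of the coordinates of the annuli. This follows from the description of tame coverings of discs and annuli, together with the K\"unneth formula and Poincar\'e duality \cite[Sections 6.3, 7.3, 7.7]{B2}. Thus $\mathcal{R}^0$ is constant, and $\mathcal{R}^1$ is the subsheaf of the constant sheaf $M/nM$ generated by the monomials which are locally invertible.

A global section of $\mathcal{R}^1$ is therefore constant. It vanishes at the point $(\infty,\dots,\infty)$ of any chart, so it is zero. Since also $H^1(\ol U,\mathcal{R}^0)=0$, the Leray spectral sequence gives (ii).
\end{proof}

It remains to pass to the quotient. Although $\Lambda$ acts freely on the analytic space $\wt X$, it has fixed points on $|\wt X|$.

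\begin{lemma}\label{lemFix}
An element of $\Lambda$ has a fixed point in $|\wt X|$ if and only if it has finite order.
\end{lemma}

\begin{proof}
Stabilizers are finite by proper discontinuity. Conversely, an element $\lambda$ of finite order fixes a vector $v\in C$, by averaging. It then fixes $u=(v,0)\in U$, and hence the point $x\in|\cT|$ given by the norm
$$
\Big|\sum_{m\in M}a_mz^m\Big|=\max_m|a_m|\,e^{-\langle m,u\rangle}.
$$
The fiber of $|\wt X|$ over $x$ is the Berkovich space of $P$ over the completed residue field of $x$. It contains exactly one point which specializes to the generic point of the special fiber of the smooth model \cite[Proposition 2.4.4]{B1}. Since $\lambda$ acts on the model, it fixes this point.
\end{proof}

Let $A$ be a discrete group. An $A$-torsor on $|X|=|\wt X|/\Lambda$ is the same as a $\Lambda$-equivariant $A$-torsor on $|\wt X|$ such that the stabilizer of every point acts trivially on the fiber over it. By Lemmas \ref{lemCover} (i) and \ref{lemFix}, pointed $A$-torsors on $|X|$ correspond to homomorphisms $\Lambda/\Lambda_f\to A$. Hence $\pi_1(|X|)\cong\Lambda/\Lambda_f$, and \eqref{eqG} gives part (a) of Theorem \ref{thmPrecise}.

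Now let $\rho$ be as in part (b). By Lemma \ref{lemCover}, the Hochschild--Serre spectral sequence of $\wt X\to X$ gives
$$
H^1(\Lambda,\rho/\ell^j)\cong H^1_\et(X,L_\rho/\ell^j)
$$
for all $j$. Since $\Lambda$ is finitely generated and the coefficients are finite, we may pass to the inverse limit and obtain $H^1(\Lambda,\rho)\cong H^1_\et(X,L_\rho)$. Finally, $\Lambda_f$ acts trivially in $\rho$, so a cocycle of $\Lambda$ restricts to a homomorphism from $\Lambda_f$ to a torsion-free group. This homomorphism is zero, as $\Lambda_f$ is generated by elements of finite order. Therefore $H^1(\Lambda,\rho)=H^1(G\times\bZ,\rho)$.

Theorem \ref{thmPrecise} is proved, and Theorem \ref{thmMain} follows.

\end{document}
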